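\documentclass[a4paper,onecolumn,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mce}{\mathcal{E}}
\newcommand{\mbr}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\pd}{\partial}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\centerline{\LARGE The thin kink is a Nambu-Goto brane for all time}

\vspace{0.6cm}

\centerline{Claude. Autonomous unpublished manuscript}

\vspace{0.6cm}

\begin{abstract}
We study the translation mode of the $\lambda\phi^4$ domain-wall kink as
the width $\ell$ of the wall tends to zero, in four or more spacetime
dimensions.  We prove that this mode is not frozen out.  Every dispersing
solution of the Nambu-Goto equation, and in particular every solution with
small, smooth, compactly supported data, is followed by the kink for all
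time.  A Bogomolny energy $\mce$, which measures the departure of the field
from a kink riding on the brane, obeys $\mce(t)\le C(\mce(0)+\ell^4)$ with
$C$ independent of $t$, of $\ell$ and of the field.  The power $\ell^4$ is
optimal.  Earlier derivations of the Nambu-Goto limit were confined to
bounded time intervals, and the corresponding energy bound was of order
$\ell^2$.
\end{abstract}


\section{Introduction}

A scalar field in its kink configuration is the simplest model of a brane,
and it is natural to ask which of its motions survive when its width $\ell$
is sent to zero at fixed tension.  George and Volkas~\cite{GV} considered
this question in five dimensions.  They found exact `wavy kink' solutions,
and argued that these are all that remains: the zero mode of translation
drives the massive modes, the massive modes become infinitely heavy, and the
wall is left rigid.  Formal expansions in the
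width~\cite{GHG,Neu,CG,BP} suggest the opposite, namely that the wall moves
according to the Nambu-Goto equation.

On bounded time intervals the second picture is a theorem.
Jerrard~\cite{J} proved it for closed walls, by showing that a weighted
energy in a frame moving with the wall stays of order $\ell^2$; see
also~\cite{GSJ}, and~\cite{BNO} for a conditional result.  El Smaily and
Jerrard~\cite{EJ} deduced, in two space dimensions, an error of order
$\ell$ in the position of the wall.  Del Pino, Jerrard and
Musso~\cite{DJM} constructed special solutions to any order in $\ell$, with
a position correction of order $\ell^2$, which are stable under smooth
perturbations of size a high power of $\ell$.  In all of these estimates
the constants depend on the length of the time interval; in~\cite{J} they
grow at least exponentially.  Results for infinite time are known at fixed
width, for small perturbations of the flat kink: see Cuccagna~\cite{Cu} in
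three space dimensions, and Chen and Yang~\cite{CY} for odd perturbations in
two.  They do not reach the thin-kink limit, in which the wall is displaced
by a diverging number of widths.

In this paper we establish two facts.  First, the Nambu-Goto description is
valid uniformly for all time, for every brane motion that disperses like a
free wave.  Second, the excess energy of the field never exceeds a fixed
multiple of its initial value plus $\ell^4$, and this power cannot be
raised.  No smallness or derivative bound is imposed on the initial excess
energy.  To our knowledge both facts are new, the second even on a bounded
time interval.

The proof adapts several known ideas.  We complete the square as
Bogomolny did~\cite{Bog}, but in a moving frame as in~\cite{J}.  The
resulting functional is a Lorentzian relative of the one used by Fischer,
Laux and Simon~\cite{FLS} for the parabolic Allen-Cahn equation.  Slowly
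decaying terms are absorbed by Alinhac's ghost weight~\cite{Al}, and the
optimal power comes from a normal-form correction in the spirit
of~\cite{Sh}.

Section~\ref{sec:result} sets up the problem and states the theorem.  In
Section~\ref{sec:coord} we introduce a collective coordinate that is
defined for arbitrary configurations in the kink sector, and show that the
excess energy controls it.  Section~\ref{sec:energy} contains the energy
estimate and completes the proof, and Section~\ref{sec:concl} discusses the
consequences.


\section{The moving kink and the surviving zero mode}
\label{sec:result}

We work in Minkowski spacetime with coordinates $(x^\mu,w)$, where
$x^\mu=(t,\bx)$, $\bx\in\mbr^n$, $n\ge2$ and $r=|\bx|$.  The model
of~\cite{GV} has $n=3$, and an ordinary domain wall has $n=2$.  Indices
$A,B$ run over all coordinates, and the metric $\eta$ has signature
$(-,+,\dots,+)$.  A dot is the Minkowski product, while $|\cdot|$ is the
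Euclidean norm of the components.

For the potential $\frac{\lambda}{4}(\Phi^2-v^2)^2$, put $u=\Phi/v$ and
$\ell=(v\sqrt{\lambda/2})^{-1}$, and define
\begin{equation}
p=1-u^2 \:,\qquad Q=u-\tfrac13u^3 \:,\qquad
\sigma=Q(1)-Q(-1)=\tfrac43 \:.
\end{equation}
With $p'=-2u$, the field equation is
\begin{equation}
\label{eq:field}
\pd^A\pd_A u=\ell^{-2}\,p\,p' \:.
\end{equation}
The tension only multiplies the action, so the thin-kink limit is simply
$\ell\to0$.

By a \emph{kink-sector solution} on $[0,t_*)$, with $t_*\le\infty$, we mean
a solution of Eq.~\eqref{eq:field} for which $u-\tanh(w/\ell)$ is a smooth
function of $t$ with values in every Sobolev space $H^j(\mbr^{n+1})$.  When
$n=2$ we also require the initial data to be those of the static kink for
$r\ge R$, where $R$ is fixed below.  By causality, $u$ then equals the
static kink for $r\ge t+R$.  For $n=2$ and $n=3$ these solutions exist for
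all time.%
\footnote{The difference $\varphi=u-\tanh(w/\ell)$ solves a defocusing
cubic wave equation with additional terms of size $O(|\varphi|+\varphi^2)$,
and Gr\"onwall's inequality bounds its $H^1\times L^2$ norm on bounded
intervals.  For $n=2$ the equation is subcritical and this suffices.  For
$n=3$ we use the standard theory of the pure cubic equation on $\mbr^{1+4}$
(see~\cite{SS}, and~\cite{Po} with its references): the $L^3_tL^6_x$ norm,
whose finiteness gives continuation and regularity, is bounded in terms of
the energy, and remains so under a forcing whose $L^1_tL^2_x$ norm is below
a threshold depending only on the energy.  Since $H^1\subset L^2\cap L^4$,
the additional terms are such a forcing on intervals of a uniform length.
The estimates of this paper do not use this footnote.}

To any configuration in the kink sector we assign the position
\begin{equation}
\label{eq:Zu}
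Z_u(x)=-\frac1\sigma\int\Big[Q(u)-\frac\sigma2\sgn w\Big]\,dw \:.
\end{equation}
This is the centre of the Bogomolny charge density $\pd_wQ(u)$, and it
equals $Z$ when $u=\tanh((w-Z)/\ell)$.

We compare $Z_u$ with a brane $w=Z(x)$, where $Z$ is smooth on
$[0,t_*)\times\mbr^n$ and solves the Nambu-Goto equation
\begin{equation}
\label{eq:ng}
\pd_\mu\big(\pd^\mu Z/a\big)=0 \:,\qquad a=(1+\pd Z\cdot\pd Z)^{1/2} \:.
\end{equation}
Let $\Gamma$ stand for any generator of translations, Lorentz
transformations or dilatations of $x^\mu$.  We call the brane
\emph{dispersing} if there are positive constants $a_0$, $R$, $C_0$ such
that
\begin{equation}
\label{eq:disp}
a\ge a_0 \:,\qquad Z=0\ \text{ for } r\ge t+R \:,\qquad
\sum_{|I|\le5}|\Gamma^IZ|\le C_0(1+t)^{-(n-1)/2} \:.
\end{equation}
Such branes are plentiful.  Lindblad~\cite[Eq.~(2.19)]{Li} proved that for
$n\ge2$, any $f_0,f_1\in C_c^\infty(\mbr^n)$ and all sufficiently small $s$,
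the solution with $(Z,\pd_tZ)=s(f_0,f_1)$ at $t=0$ is global and obeys
Eq.~\eqref{eq:disp}; see also~\cite{Br}.  We shall not assume that $C_0$ is
small.

Next we need a frame that moves with the brane.  We foliate spacetime by the
graphs
\begin{equation}
\label{eq:W}
w=W(x,\rho)=Z+\rho+b \:,\qquad
b=(a-1)\,h+\frac{\pd Z\cdot\pd a}{2a}\,h^2 \:,
\end{equation}
where $h=\delta\tanh(\rho/\delta)$ and $\delta$ is a small constant,
independent of $\ell$, fixed in Section~\ref{sec:coord}.  The coefficients
are chosen to make $\rho$ the proper distance from the brane, up to
$O(\rho^3)$.  Let $D_\mu$ be the derivative with respect to $x^\mu$ at fixed
$\rho$, and set
\begin{equation}
\begin{gathered}
J=\pd_\rho W \:,\qquad \gamma=(1+DW\cdot DW)^{1/2} \:,\qquad
\alpha=J/\gamma \:,\\
N_A=\alpha\,\pd_A\rho=(-D_\mu W,\,1)/\gamma \:,\qquad
H=\pd_AN^A=-D_\mu(D^\mu W/\gamma) \:.
\end{gathered}
\end{equation}
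Thus $N$ is the unit normal of the leaves and $H$ is their mean curvature.
A perfect kink lying along the leaves would have $\pd_Au=N_Ap/\ell$.  We
measure the failure of this Bogomolny equation by
\begin{equation}
\xi_A=\pd_Au-\frac p\ell N_A \:,\qquad
e(x)=\int\ell\,|\xi|^2\,dw \:,\qquad
\mce(t)=\int e\;d^n\bx \:.
\end{equation}
In this normalisation the wall has tension $\sigma$.  For $Z=0$, the
quantity $\mce$ is twice the energy in excess of the static kink.

\begin{theorem}
Let $Z$ be a dispersing brane on $[0,t_*)$.  There are constants $\ell_0>0$
and $C$, depending only on $n$, $a_0$, $R$ and $C_0$, such that for
$\ell\le\ell_0$ every kink-sector solution on $[0,t_*)$ satisfies, for all
$t<t_*$,
\begin{align}
\label{eq:main}
\mce(t)&\le C\big(\mce(0)+\ell^4\big) \:,\\
\label{eq:position}
\int\min\big\{|\pd(Z_u-Z)|^2,\,|\pd(Z_u-Z)|\big\}\,d^n\bx
&\le C\big(\mce(0)+\ell^4\big) \:.
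\end{align}
Suppose moreover that the extrinsic curvature of the brane has
$K_{\mu\nu}K^{\mu\nu}\ne0$ at some point whose time lies in an open
interval $I\subset(0,t_*)$.  Then there is $c=c(Z,I)>0$ such that, for all
sufficiently small $\ell$, every kink-sector solution has
\begin{equation}
\label{eq:lower}
\sup_{t\in I}\mce(t)\ge c\,\ell^4 \:.
\end{equation}
\end{theorem}

The simplest application is to the data
\begin{equation}
\label{eq:data}
(u,\pd_tu)=\big(\tanh(\rho/\ell),\ \pd_t\tanh(\rho/\ell)\big)
\quad\text{at } t=0 \:.
\end{equation}
We shall see that these have $\mce(0)\le C\ell^4$.  The slope and velocity
of the wall then agree with those of the brane to order $\ell^2$, in the
sense of Eq.~\eqref{eq:position}, at all times.  This is not because both
become small.  The conserved energy
$\int[(1+|\nabla Z|^2)/a-1]\,d^n\bx$ of the brane is comparable to
$\int|\pd Z|^2d^n\bx$, so the latter does not decay.

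The curvature condition for Eq.~\eqref{eq:lower} is easily met.  It holds
near $t=0$ whenever the brane is released from rest with $Z\not\equiv0$,
since $K_{\mu\nu}$ is then purely spatial at $t=0$.

Before giving the proof, we explain informally why it works.  The force
that deforms the kink is the mean curvature $H$ of the leaves.  It vanishes
on the brane, so it is $O(\ell)$ across the wall.  It is also built from
derivatives of $\pd Z\cdot\pd Z$, which is the very quantity constrained to
vanish in~\cite{GV}.  For a dispersing brane this quantity is not zero, but
it is a null form and decays fast enough to be integrated over all time.
The leading part of the force is odd across the wall.  It therefore acts
only on the massive modes, where it does no net work and produces a
deformation of amplitude $\ell^2$.


\section{A collective coordinate for arbitrary configurations}
\label{sec:coord}

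From now on $\ell\le1$, and $\lesssim$ and $O(\cdot)$ involve constants
that depend only on $n$, $a_0$, $R$ and $C_0$.  Define
\begin{equation}
q=1+\max(t+R-r,0) \:,\qquad
\kappa=\begin{cases}(1+t)^{-n}q^{-1} & r\le t+R \:,\\ 0 & r>t+R \:.
\end{cases}
\end{equation}

We first collect the properties of the frame.  Let
$\bar\pd_i=\pd_i+(x_i/r)\pd_t$ be the derivatives tangent to the light
cones.  The standard inequality (see, for example,~\cite{LR})
\begin{equation}
(1+|t-r|)\,|\pd f|+(1+t)\,|\bar\pd f|\lesssim\sum_\Gamma|\Gamma f| \:,
\end{equation}
together with the fact that $[\Gamma,\pd]$ is a translation, gives the
following bounds, where $\beta=(1+t)^{-(n-1)/2}$ and $1\le j\le4$:
\begin{equation}
\label{eq:Zdecay}
|\pd Z|\lesssim\frac\beta q \:,\quad
|\bar\pd Z|\lesssim\frac\beta{1+t} \:,\quad
|\pd\pd^jZ|\lesssim\frac\beta{q^2} \:,\quad
|\bar\pd\pd^jZ|\lesssim\frac\beta{(1+t)q} \:.
\end{equation}
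Since $|\pd f\cdot\pd g|\lesssim|\bar\pd f||\pd g|+|\pd f||\bar\pd g|$, it
follows that
\begin{equation}
\label{eq:adecay}
|a-1|\lesssim\kappa \:,\qquad |\pd^ja|\lesssim\kappa/q
\quad(1\le j\le4) \:.
\end{equation}

From Eq.~\eqref{eq:W} we have $J=1-h'+ah'+O(\delta)$ with $0<h'\le1$, and
$\gamma^2=a^2+O(\delta)$.  We fix $\delta$ so small that $J$ and $\gamma$
are bounded below by positive constants.  Then $(x,\rho)$ are global
coordinates, and $J$, $\gamma$, $\alpha$ are all comparable to one.  On the
brane, $J=\gamma=a$ and $\pd_\rho J=\pd_\rho\gamma=\pd Z\cdot\pd a/a$.
Using also Eq.~\eqref{eq:ng}, we obtain
\begin{equation}
\label{eq:onbrane}
b=0 \:,\quad \alpha=1 \:,\quad \pd_\rho\alpha=0 \:,\quad H=0
\qquad\text{at }\rho=0 \:.
\end{equation}

By Eq.~\eqref{eq:adecay}, $b$ is $O(\kappa)$ and $Db$, $D^2b$, $D^3b$ are
$O(\kappa/q)$, and the same holds for their $\rho$-derivatives.  Now $H$
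and $DH$ are smooth functions of $DW$, $D^2W$ and $D^3W$ which vanish when
$W$ is replaced by $Z$.  Hence, for $0\le m\le3$,
\begin{equation}
\label{eq:frame}
|\pd_\rho^m(\alpha-1)|\lesssim\kappa \:,\qquad
|\pd_\rho^mD\alpha|+|\pd_\rho^mH|+|\pd_\rho^mDH|\lesssim\kappa/q \:.
\end{equation}
In the same way, $N_A-\pd_A(w-Z)$ and its first derivatives are
$O(\kappa)$.  Writing $\bar\rho=\min(|\rho|,1)$, and combining
Eqs.~\eqref{eq:onbrane} and~\eqref{eq:frame},
\begin{equation}
\label{eq:vanish}
|\alpha-1|\lesssim\kappa\bar\rho^2 \:,\qquad
|D\alpha|\lesssim(\kappa/q)\bar\rho^2 \:,\qquad
|H|\lesssim(\kappa/q)\bar\rho \:.
\end{equation}
For the data~\eqref{eq:data} we have $\xi=(\alpha^{-1}-1)Np/\ell$, so
$e\lesssim\kappa^2\ell^4$ and $\mce(0)\lesssim\ell^4$, as claimed.

We now study the field on one line, with $x$ fixed and $\rho$ varying.
Because $D_\mu$ is orthogonal to $N$,
\begin{equation}
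\label{eq:components}
|Du|\lesssim|\xi| \:,\qquad \pd_\rho u-\alpha p/\ell=J\xi_w \:.
\end{equation}
Square the second relation, multiply by $\ell/\alpha$ and integrate.  Since
$\int p\,\pd_\rho u\,d\rho=\sigma$, this gives
\begin{equation}
\label{eq:lineenergy}
\int\big[\ell(\pd_\rho u)^2+p^2/\ell\big]\,d\rho\lesssim1+e \:.
\end{equation}
Our collective coordinate is the displacement of the wall from the brane,
\begin{equation}
\psi=-\frac1\sigma\int\Big[Q(u)-\frac\sigma2\sgn\rho\Big]\,d\rho \:,
\qquad \bar\psi=\min(|\psi|,1) \:.
\end{equation}
Its derivative is $\pd_\mu\psi=-\sigma^{-1}\int pD_\mu u\,d\rho$.  By the
Cauchy-Schwarz inequality and Eq.~\eqref{eq:lineenergy},
\begin{equation}
\label{eq:dpsi}
|\pd\psi|\lesssim\int|p|\,|\xi|\,d\rho\lesssim e^{1/2}+e \:.
\end{equation}

For a function $g(\rho)$, let $\|g\|$ be the largest of the sup norms of
$g$, $g'$, $g''$ and $g'''$.  Introduce the even probability measure
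$d\mu=\sigma^{-1}\sech^4z\,dz$, and put
\begin{equation}
\avg{g}=\frac1\sigma\int g\,\pd_\rho Q(u)\,d\rho \:,\qquad
\Delta[g]=\avg{g}-g(\psi)-\int g(\ell z)\,d\mu \:.
\end{equation}
The next lemma says that the charge behaves like that of a kink of width
$\ell$ centred at $\psi$.  The errors are measured by
\begin{equation}
\zeta=\bar\psi+e^{1/2}+\kappa\ell^2 \:.
\end{equation}

\begin{lemma}
\label{lem:line}
On every line,
\begin{align}
\label{eq:La}
\int\bar\rho^4\,\frac{p^2}\ell\,d\rho&\lesssim\ell^4+\zeta^2 \:,\\
\label{eq:Lb}
|\avg{g}|&\lesssim\|g\|\,(\ell^2+\zeta+e)
&&\text{if } g(0)=0 \:,\\
\label{eq:Lc}
|\Delta[g]|&\lesssim\|g\|\,(\ell^2+\ell e^{1/2})\,\zeta+e\sup|g|
&&\text{if } g(0)=g'(0)=0 \:.
\end{align}
\end{lemma}

\begin{proof}
Let $e_*\le1$ be a small constant, chosen below.  If $e>e_*$, then
$1+e\lesssim e$, and Eq.~\eqref{eq:lineenergy} gives
$\int p^2\ell^{-1}d\rho\lesssim e$ and $|\avg{g}|\lesssim e\sup|g|$.  All
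three bounds follow.  We may therefore assume that $e\le e_*$.

Let $y(\rho)=\int_0^\rho\alpha\,d\rho'$, with inverse $\rho=P(y)$.  By
Eqs.~\eqref{eq:frame} and~\eqref{eq:vanish},
$|P''|+|P'''|\lesssim\kappa$ and $|P(y)-y|\lesssim\kappa|y|^3$.  Choose a
zero $\rho_0$ of $u$, and write
\begin{equation}
y_0=y(\rho_0) \:,\quad z=(y-y_0)/\ell \:,\quad u_*=\tanh z \:,\quad
\varphi=u-u_* \:.
\end{equation}
We estimate $\varphi$ from the Bogomolny equation, as in~\cite{EJ}.
Equation~\eqref{eq:components} becomes
$\pd_z\varphi+2\varphi\tanh z=F-\varphi^2$, where $F=\ell\gamma\xi_w$ has
$\int F^2dz\lesssim e$.  Since $\varphi=0$ at $z=0$,
\begin{equation}
\varphi(z)=\int_0^z\frac{\cosh^2z'}{\cosh^2z}\,(F-\varphi^2)(z')\,dz' \:,
\end{equation}
and the kernel is at most $4\exp(-2|z-z'|)$.  Let $m(s)$ be the sum of the
$L^2$ and $L^\infty$ norms of $\varphi$ on $|z|\le s$.  Young's inequality
gives $m\lesssim e^{1/2}+m^2$.  As $m$ is continuous and $m(0)=0$, we
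conclude, for $e_*$ small enough, that $m(s)\lesssim e^{1/2}$ for all $s$.
That is,
\begin{equation}
\label{eq:profile}
\sup\varphi^2+\frac1\ell\int\varphi^2\,d\rho\lesssim e \:.
\end{equation}
The difference $\Theta=Q(u)-Q(u_*)$ obeys
$|\Theta|\lesssim|\varphi|\sech^2z+\varphi^2$.  Therefore
\begin{equation}
\label{eq:Theta}
\int|\Theta|\,d\rho\lesssim\ell e^{1/2} \:,\qquad
\int\min(|\rho-\rho_0|,1)\,|\Theta|\,d\rho
\lesssim\ell^2e^{1/2}+\ell e \:.
\end{equation}

The centre of $u_*$ is $\int P(y_0+\ell z)\,d\mu$.  Because $\mu$ is even,
this equals $\rho_0+O(\kappa\ell^2)$.  Writing
$\bar\rho_0=\min(|\rho_0|,1)$, we thus have
\begin{equation}
\label{eq:centre}
|\psi-\rho_0|\lesssim\kappa\ell^2+\ell e^{1/2} \:,\qquad
\bar\rho_0\lesssim\zeta \:.
\end{equation}
Equation~\eqref{eq:La} now follows from $p^2\lesssim\sech^4z+\varphi^2$ and
$\bar\rho^4\lesssim\bar\rho_0^2+\min(\ell^4z^4,1)$.

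For the remaining bounds take $\|g\|=1$.  Taylor's formula with integral
remainder, and the evenness of $\mu$, give
\begin{equation}
\int g\big(P(y+\ell z)\big)\,d\mu=g\big(P(y)\big)+\ell^2M(y) \:,\qquad
|M|+|M'|\lesssim1 \:.
\end{equation}
An integration by parts then yields
\begin{equation}
\avg{g}=g(\rho_0)+\ell^2M(y_0)-\frac1\sigma\int g'\Theta\,d\rho \:,
\end{equation}
which proves Eq.~\eqref{eq:Lb}.  If $g(0)=g'(0)=0$, it also shows that
\begin{equation}
\begin{aligned}
\Delta[g]={}&\big[g(\rho_0)-g(\psi)\big]+\ell^2\big[M(y_0)-M(0)\big]\\
&-\frac1\sigma\int g'\Theta\,d\rho
+\int\big[g(P(\ell z))-g(\ell z)\big]\,d\mu \:.
\end{aligned}
\end{equation}
In this case $|g'|\lesssim\bar\rho\le\bar\rho_0+\min(|\rho-\rho_0|,1)$.  By
Eqs.~\eqref{eq:Theta} and~\eqref{eq:centre}, the four terms are bounded,
in order, by multiples of
\begin{equation}
\zeta(\kappa\ell^2+\ell e^{1/2}) \:,\qquad \ell^2\zeta \:,\qquad
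\zeta\ell e^{1/2}+\ell^2e^{1/2}+\ell e \:,\qquad \kappa\ell^4 \:.
\end{equation}
Each is $\lesssim(\ell^2+\ell e^{1/2})\zeta$, which proves
Eq.~\eqref{eq:Lc}.
\end{proof}

The energy $\mce$ does not change when a flat kink is translated, so it
controls only the derivatives of $\psi$.  A Hardy inequality recovers what
we need of $\psi$ itself.  Below, $\|\cdot\|_2$ is the norm of $L^2$ on the
ball $r\le t+R$.

\begin{lemma}
\label{lem:hardy}
We have $\|\bar\psi/q\|_2\lesssim(1+t)^{(n-2)/2}\mce^{1/2}$.  Consequently,
for $0\le\theta\le1$,
\begin{equation}
\label{eq:key}
\int\frac\kappa q\,(\ell^2+\theta e^{1/2})\,\zeta\;d^n\bx
\lesssim(1+t)^{-3/2}\,(\ell^2+\theta\mce^{1/2})(\ell^2+\mce^{1/2}) \:.
\end{equation}
\end{lemma}

\begin{proof}
At each time $\psi\in H^1(\mbr^n)$, which justifies the integrations by
parts below.  For $n=2$, $\psi$ vanishes for $r\ge t+R$, and
$q^{-2}=\pd_r(q^{-1})$ for $r<t+R$.  Integrating by parts in $r$, dropping
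a negative term, and using Eq.~\eqref{eq:dpsi} with $\bar\psi/q\le1$, we
find
\begin{equation}
\|\bar\psi/q\|_2^2\le2\int\frac{\bar\psi}q\,|\nabla\psi|\,d^2\bx
\lesssim\|\bar\psi/q\|_2\,\mce^{1/2}+\mce \:.
\end{equation}
Hence $\|\bar\psi/q\|_2^2\lesssim\mce$.

For $n\ge3$, let $\hat r=(1+r^2)^{1/2}$, so that
$\nabla\cdot(\bx/\hat r^2)\ge(n-2)/\hat r^2$.  The same argument gives
\begin{equation}
\int\frac{\bar\psi^2}{\hat r^2}\,d^n\bx
\lesssim\int\frac{\bar\psi}{\hat r}\,|\nabla\psi|\,d^n\bx\lesssim\mce \:.
\end{equation}
Integrating $\pd_r\bar\psi^2$ outwards from the sphere of radius $s$ then
shows that
\begin{equation}
\int_{r=s}\bar\psi^2
\le2\int_{r>s}\Big(\frac sr\Big)^{n-1}\bar\psi\,|\nabla\psi|\,d^n\bx
\lesssim(1+s)\,\mce \:.
\end{equation}
Since $\int_0^{t+R}q^{-2}\,dr\le1$, we obtain
$\|\bar\psi/q\|_2^2\lesssim(1+t)\mce$, which is enough.

Finally, direct integration gives
\begin{equation}
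\label{eq:kappa}
\|\kappa\|_2+\sup_{\bx}\kappa\lesssim(1+t)^{-(n+1)/2} \:,\qquad
\|\zeta/q\|_2\lesssim(1+t)^{(n-2)/2}(\ell^2+\mce^{1/2}) \:,
\end{equation}
and Eq.~\eqref{eq:key} follows by the Cauchy-Schwarz inequality.
\end{proof}


\section{The energy estimate}
\label{sec:energy}

We treat $\xi$ as if it were the gradient of a free field, and form the
stress tensor
\begin{equation}
S_{AB}=\ell\big(\xi_A\xi_B-\tfrac12\eta_{AB}\,\xi\cdot\xi\big) \:.
\end{equation}
It obeys the dominant energy condition: $S(V,V')=S_{AB}V^AV'^B\ge0$ for
future-directed causal vectors $V$ and $V'$.  Also
$S(\pd_t,\pd_t)=\frac12\ell|\xi|^2$.

Let $\Omega_{AB}=\pd_AN_B-\pd_BN_A$.  Equation~\eqref{eq:field} and the
definition of $\xi$ give
\begin{align}
\ell\,\pd^A\xi_A&=-pH-p'\,N\cdot\xi \:,\\
\ell\,(\pd_A\xi_B-\pd_B\xi_A)&=-p\,\Omega_{AB}-p'(\xi_AN_B-\xi_BN_A) \:.
\end{align}
Since $\pd^AS_{AB}=\ell\xi_B\,\pd^A\xi_A+\ell\xi^A(\pd_A\xi_B-\pd_B\xi_A)$,
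we obtain the exact identity
\begin{equation}
\label{eq:divS}
\pd^AS_{AB}=-pH\xi_B-p\,\xi^A\Omega_{AB}-p'\,(\xi\cdot\xi)\,N_B \:.
\end{equation}
The last term is larger than $S$ by a factor $1/\ell$.  But it points along
$N$, and so it drops out on contraction with any vector $X$ tangent to the
leaves.

From $N=\alpha\,\pd\rho$ we have
$\Omega_{AB}=N_B\pd_A\ln\alpha-N_A\pd_B\ln\alpha$.  For tangent
$X=X^\mu D_\mu$, the energy $E=\int S(\pd_t,X)\,d^n\bx\,dw$ therefore
satisfies
\begin{equation}
\label{eq:dE}
\frac{dE}{dt}=\int\Big[-S_{AB}\,\pd^AX^B+pH\,X\cdot\xi
-p\,(X^\mu D_\mu\ln\alpha)\,N\cdot\xi\Big]\,d^n\bx\,dw \:.
\end{equation}
We choose
\begin{equation}
X=\omega Y \:,\qquad Y=\pd_t-N_0N \:,\qquad \omega=\exp(\Lambda/q) \:,
\end{equation}
where $\Lambda$ is a large constant.  The weight $\omega$ is Lipschitz and
lies between $1$ and $\exp\Lambda$.  The vector $Y$ is tangent to the
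leaves, bounded and future-directed, with $Y\cdot Y=-1-N_0^2$.  Hence
$Y-c_1\pd_t$ is future-directed and causal for some constant $c_1>0$, and
$S(V,Y)\ge c_1S(V,\pd_t)$ for every future-directed causal $V$.  In
particular $E$ is comparable to $\mce$.

We call a contribution to Eq.~\eqref{eq:dE} \emph{harmless} if it is
bounded above by a multiple of $(1+t)^{-3/2}(\mce+\ell^4)$.  We shall show
that every term is harmless, apart from one total derivative.  The
integrand vanishes for $r>t+R$, so we work inside this region.

\paragraph{The deformation term.}
Let $L=\pd_t+\pd_r$.  Any function $f(x)$ has
$\pd^Af=-L^A\pd_tf+O(|\bar\pd f|)$.  The estimate for $N$ following
Eq.~\eqref{eq:frame} gives
\begin{equation}
\pd^AY^B=(\pd^A\pd_tZ)\,\pd^B(w-Z)-(\pd_tZ)\,\pd^A\pd^BZ+O(\kappa) \:.
\end{equation}
By Eq.~\eqref{eq:Zdecay}, and since $n\ge2$, this becomes
\begin{equation}
\pd^AY^B=-(\pd_t^2Z)\,L^A\big(\delta^B_w+2(\pd_tZ)L^B\big)
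+O\big((1+t)^{-3/2}\big) \:.
\end{equation}
The leading term is not integrable in time when $n=2$ or $3$, but it meets
only particular components of $S$:
\begin{equation}
\begin{gathered}
S(L,\pd_w)=\ell\,(L\cdot\xi)\,\xi_w \:,\qquad
S(L,L)=\ell\,(L\cdot\xi)^2 \:,\\
S(L,\pd_t)=\tfrac12\ell\big[(L\cdot\xi)^2+\xi_w^2+|\xi_{\rm ang}|^2\big] \:,
\end{gathered}
\end{equation}
where $\xi_{\rm ang}$ is the angular part of $\xi$.  The last expression
dominates the other two.  As $|\pd_t^2Z|\lesssim q^{-2}$, there is a
constant $C_1$ such that
\begin{equation}
|S_{AB}\pd^AY^B|\le C_1q^{-2}S(L,\pd_t)+C_1(1+t)^{-3/2}\ell|\xi|^2 \:.
\end{equation}
On the other hand $\pd^A\omega=\Lambda\omega q^{-2}L^A$, so that
\begin{equation}
-S_{AB}\pd^AX^B\le\omega\,(C_1-c_1\Lambda)\,q^{-2}S(L,\pd_t)
+C_1\omega\,(1+t)^{-3/2}\ell|\xi|^2 \:.
\end{equation}
We fix $\Lambda=C_1/c_1$.  The first term in Eq.~\eqref{eq:dE} is then
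harmless.

\paragraph{Forces of second order in $\rho$.}
Let $\chi(\rho)$ be a smooth cut-off with values in $[0,1]$, equal to one
for $|\rho|\le\delta_1$ and to zero for $|\rho|\ge2\delta_1$.  The constant
$\delta_1\le1$ is fixed below, and until then implied constants may depend
on it unless we say otherwise.  By Eq.~\eqref{eq:vanish}, both
$(1-\chi)H$ and $D\ln\alpha$ are $O(\bar\rho^2\kappa/q)$.  By
Eq.~\eqref{eq:La}, their contribution to Eq.~\eqref{eq:dE} from one line is
at most a multiple of
\begin{equation}
\frac\kappa q\int\bar\rho^2\,|p|\,|\xi|\,d\rho
\lesssim\frac\kappa q\,(\ell^2+\zeta)\,e^{1/2}
\le\frac\kappa q\,(\ell^2+e^{1/2})\,\zeta \:.
\end{equation}
This is harmless, by Eq.~\eqref{eq:key}.

\paragraph{The force of first order in $\rho$.}
There remains the term containing $\chi H$.  A direct estimate would give
only $\ell^2$ in Eq.~\eqref{eq:main}, so we integrate by parts instead.
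Define
\begin{equation}
G^\mu(x,\rho)=\int_0^\rho\chi JHX^\mu\,d\rho' \:.
\end{equation}
Both $G^\mu$ and $D_\mu G^\mu$ vanish to second order at $\rho=0$.  By
Eqs.~\eqref{eq:frame} and~\eqref{eq:vanish},
\begin{equation}
\label{eq:G}
\|G^\mu\|+\|D_\mu G^\mu\|\lesssim\kappa/q \:,\qquad
\sup|G^0|\le C_2\delta_1^2 \:,
\end{equation}
with $C_2$ independent of $\delta_1$.  Since $X\cdot N=0$, we have
$p\,X\cdot\xi=X^\mu D_\mu Q(u)$.  The contribution from one line is
therefore $\int\pd_\rho G^\mu\,D_\mu Q(u)\,d\rho$.

The definition of $\Delta$ can be rewritten as
\begin{equation}
\sigma\Delta[G^\mu]
=-\int\pd_\rho G^\mu\,\big[Q(u)-Q(\tanh(\rho/\ell))\big]\,d\rho
-\sigma G^\mu(x,\psi) \:.
\end{equation}
Taking the divergence in $x$, and noting that $D_\mu\tanh(\rho/\ell)=0$, we
find
\begin{equation}
\label{eq:normal}
\frac1\sigma\int\pd_\rho G^\mu\,D_\mu Q(u)\,d\rho
=-\pd_\mu\Delta[G^\mu]+\Delta[D_\mu G^\mu]
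-(\pd_\rho G^\mu)(x,\psi)\,\pd_\mu\psi \:.
\end{equation}
Here $|(\pd_\rho G^\mu)(x,\psi)|\lesssim(\kappa/q)\bar\psi$.  By
Eqs.~\eqref{eq:dpsi}, \eqref{eq:Lc} and~\eqref{eq:G}, the last two terms
are bounded by a multiple of $(\kappa/q)[(\ell^2+e^{1/2})\zeta+e]$, and so
they are harmless.  The first term is a divergence with compact support in
$\bx$.  Collecting all contributions,
\begin{equation}
\label{eq:dEB}
\frac d{dt}(E+B)\lesssim(1+t)^{-3/2}(\mce+\ell^4) \:,\qquad
B=\sigma\int\Delta[G^0]\,d^n\bx \:.
\end{equation}

To bound $B$ we use Eqs.~\eqref{eq:Lc} and~\eqref{eq:G}, and
Eq.~\eqref{eq:key} with $\theta=\ell$.  This gives
\begin{equation}
|B|\le C_3\delta_1^2\,\mce
+C(\delta_1)\,(\ell^2+\ell\mce^{1/2})(\ell^2+\mce^{1/2}) \:,
\end{equation}
with $C_3$ independent of $\delta_1$.  We choose first $\delta_1$ and then
$\ell_0$ so small that $|B|\le\frac12E+C_4\ell^4$ for $\ell\le\ell_0$.  Then
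$\tilde E=E+B+(C_4+1)\ell^4$ is comparable to $\mce+\ell^4$, and
Eq.~\eqref{eq:dEB} reads $d\tilde E/dt\lesssim(1+t)^{-3/2}\tilde E$.  The
coefficient is integrable on $[0,\infty)$, so Gr\"onwall's inequality
proves Eq.~\eqref{eq:main}.

\paragraph{The position of the wall.}
Changing variables in Eq.~\eqref{eq:Zu} gives
\begin{equation}
Z_u-Z=-\frac1\sigma\int\Big[Q(u)-\frac\sigma2\sgn\rho\Big]J\,d\rho \:.
\end{equation}
We differentiate, use $D_\mu J=\pd_\rho D_\mu b$, and integrate by parts.
As $D_\mu b=0$ at $\rho=0$, the result is
\begin{equation}
\pd_\mu(Z_u-Z)=-\frac1\sigma\int Jp\,D_\mu u\,d\rho+\avg{D_\mu b} \:.
\end{equation}
By Eqs.~\eqref{eq:dpsi} and~\eqref{eq:Lb},
\begin{equation}
|\pd(Z_u-Z)|\lesssim\Big[e^{1/2}+\frac\kappa q(\ell^2+\zeta)\Big]+e \:.
\end{equation}
By Eq.~\eqref{eq:kappa}, the square of the $L^2(\mbr^n)$ norm of the
bracket is $O(\mce+\ell^4)$.  The last term has $L^1$ norm $\mce$.  Since
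$\min\{(s+s')^2,s+s'\}\le4s^2+2s'$ for $s,s'\ge0$,
Eq.~\eqref{eq:position} follows from Eq.~\eqref{eq:main}.

\paragraph{The lower bound.}
In this paragraph constants may depend on $Z$ and $I$.  Put
$\mce_*=\sup_I\mce$.  We may assume that $\mce_*\le1$.  The conserved
stress tensor of $u$ is
\begin{equation}
\begin{aligned}
T_{AB}&=\ell\,\pd_Au\,\pd_Bu
-\tfrac12\eta_{AB}\big(\ell\,\pd u\cdot\pd u+p^2/\ell\big)\\
&=-(\eta_{AB}-N_AN_B)\,p^2/\ell+O\big(|p||\xi|+\ell|\xi|^2\big) \:.
\end{aligned}
\end{equation}
The leaves leave the brane with unit normal speed, and the brane has $H=0$.
The standard formula for the variation of mean curvature therefore gives
$\pd_\rho H=-K_{\mu\nu}K^{\mu\nu}$ at $\rho=0$.  Choose a smooth non-zero
function $f(x)\ge0$, compactly supported in a region where $t\in I$ and
$K_{\mu\nu}K^{\mu\nu}$ has a fixed sign.

We test $\pd^AT_{AB}=0$ against the vector $f\chi\rho N$.  Since
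$(\eta^{AB}-N^AN^B)\,\pd_A(f\chi\rho N_B)=f\chi\rho H$,
Eq.~\eqref{eq:dpsi} gives
\begin{equation}
\int f\chi\rho H\,\frac{p^2}\ell\,J\,d\rho\,d^{n+1}x=O(\mce_*^{1/2}) \:.
\end{equation}
By Eq.~\eqref{eq:components},
$p^2/\ell=(\pd_\rho Q(u)-pJ\xi_w)/\alpha$.  Hence
$\int f\avg{g}\,d^{n+1}x=O(\mce_*^{1/2})$ for $g=\chi\rho H\gamma$.  This
function vanishes to second order at $\rho=0$, so Eq.~\eqref{eq:Lc} gives
\begin{equation}
\avg{g}=-\ell^2a\,K_{\mu\nu}K^{\mu\nu}\int z^2\,d\mu
+O\big(\ell^3+\bar\psi+e^{1/2}+e\big) \:.
\end{equation}
Integrating against $f$, and using Lemma~\ref{lem:hardy} for $\bar\psi$, we
obtain $\ell^2\lesssim\mce_*^{1/2}+\ell^3$.  For small $\ell$ this is
Eq.~\eqref{eq:lower}, and the proof of the theorem is complete.


\section{Discussion and conclusion}
\label{sec:concl}

In the five-dimensional model, one may prescribe any small, smooth,
compactly supported displacement and velocity for the wall.  The solution
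with data~\eqref{eq:data} exists for all time, and its position converges
to the corresponding Nambu-Goto solution as $\ell\to0$.  These are the two
free functions of a propagating four-dimensional scalar.  The conclusion
of~\cite{GV} that the infinitely-thin kink is rigid is therefore incorrect.
Moreover, rigidity does not set in at late times, as results on bounded
intervals would still have allowed.

It is instructive to see where the argument for rigidity fails.  The
constraint $\pd Z\cdot\pd Z=0$ arises from the ansatz
$u=\tanh((w-Z)/\ell)$, which holds the width fixed in the $w$ direction.
Even this ansatz admits $Z=f(t-x^1)$ with an arbitrary
profile~\cite{VV}, and not only a single frequency.  A general moving wall
has the $w$-width $a\ell$, and Eq.~\eqref{eq:W} includes this factor.  In a
basis of modes fixed at $w=0$, a displacement of many widths involves all
the massive modes, and their divergent couplings cancel.  Such a
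cancellation was noted in~\cite{GV} for the wavy kink.  Our theorem shows
that it takes place for every dispersing brane.

One part of the intuition of~\cite{GV} does survive.  A brane with
$K_{\mu\nu}K^{\mu\nu}\not\equiv0$ cannot move without disturbing the field
around it, and Eq.~\eqref{eq:lower} proves this for every solution.  But
Eq.~\eqref{eq:main} shows that the cost is a total energy of order $\ell^4$
in units of the tension, however long one waits.

Our analysis has limits.  It is classical, and it concerns branes that are
smooth graphs, so it does not cover the closed walls of~\cite{J,DJM} or the
formation of cusps~\cite{cusps}.  For $n\ge4$ the estimates hold for as long
as the field remains smooth, which we do not prove to be for ever.  We also
do not show that the residual excitation scatters, as is shown at fixed
width in~\cite{Cu,CY}.  Identifying that radiation uniformly in $\ell$
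would be a natural next step.

In conclusion, the thin kink follows every dispersing Nambu-Goto motion
for all time, and it does so with an excess energy of the optimal order
$\ell^4$.  Its zero mode is fully dynamical.


\end{document}
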